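# Distances in random maps on surfaces of growing genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a uniform random bipartite quadrangulation with $n$ faces on a surface of Euler characteristic $2-2h$, orientable or not. We determine its distances to first order in the whole range $1\ll h\ll n$. With $L=(n/90h)^{1/4}\log h$, the distance between two random vertices, the radius and the diameter are asymptotic to $L$, $2L$ and $3L$, and balls grow exponentially. As a consequence, the diameter of the Brownian surface of genus $h$ and unit area is asymptotic to $3(80h)^{-1/4}\log h$. The proof starts from the bijection of Chapuy and Dołęga. Its main step shows that the scheme of a random labeled unicellular map is an expander.

## 1. Introduction

### 1.1. Random maps

A *map* is a graph embedded in a closed surface in such a way that all faces are discs. A surface has *type* $h$ if its Euler characteristic is $2-2h$; for orientable surfaces the type is the genus. Uniform bipartite quadrangulations with $n$ faces are the standard model of a random metric on a given surface. This paper describes how their distances depend on the surface.

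### 1.2. Fixed surfaces and linear genus

On a fixed surface, distances have order $n^{1/4}$. This was proved by Chassaing and Schaeffer [CS] for the sphere, and extended to orientable surfaces through the Marcus–Schaeffer bijection [CMS]. Chapuy and Dołęga [CD] generalized the bijection to all surfaces, and deduced that the rescaled radius and profile always converge. In the orientable case the whole metric space converges to a *Brownian surface* [LG, Mi, BM]. These results do not say how the limits behave when $h$ is large.

At the other extreme the genus is proportional to $n$, and the local geometry is hyperbolic [BL]. For orientable triangulations, Budzinski, Chapuy and Louf [BCL] showed that distances then have order $\log n$. They conjectured that the typical distance and the diameter have first-order asymptotics, with ratio $3$. Lions [Li] recently obtained those of the typical distance.

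To our knowledge, even the order of magnitude of distances was unknown between these two regimes. The same holds for Brownian surfaces of large genus, and for non-orientable surfaces of unbounded type.

### 1.3. Growing surfaces and main results

We treat every sequence of surfaces, orientable or not, with $h\to\infty$ and $h=o(n)$. No condition is imposed on the speed of either limit. We prove that

$$
\text{typical distance}\sim L,\qquad \text{radius}\sim 2L,\qquad \text{diameter}\sim 3L,\qquad L=\Big(\frac{n}{90h}\Big)^{1/4}\log h .
\tag{1.1}
$$

For $0<a\le 1$, the ball of radius $aL$ around a typical vertex contains a fraction $h^{a-1+o(1)}$ of the vertices. Thus volumes grow exponentially, at rate $(90h/n)^{1/4}$. None of these constants depends on orientability. Letting $n$ tend to infinity first, we obtain the same asymptotics for Brownian surfaces.

The bijection of [CD] turns distances into labels on a unicellular map. The difficulty is that the labels bias the law of the underlying graph by a non-local weight. We control this weight under deletion and contraction of edges, and deduce that the scheme of the map is an expander. Expansion implies that differences of labels have exponential tails, with the exact rate. This one estimate gives the three upper bounds in (1.1).

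### 1.4. Related problems

The ratio $3$ is familiar from barely supercritical random graphs, where it also comes from long trees hanging on a well-connected kernel [DKLP]. Unicellular maps without labels were studied in sublinear genus by Janson and Louf [JL]. Large expander subgraphs were found in linear genus by Louf [Lo] and by Lions and Louf [LL].

The decomposition along schemes, and the idea of ordering their vertices by label, come from [CMS]. Lemma 2.2 below is in the spirit of results of Benjamini, Häggström and Mossel [BHM] and of Kahn [Ka] on random graph homomorphisms.

### 1.5. Open questions

Our proof does not give sharp constants when $h/n$ tends to a positive limit, because it treats labels as almost continuous. We also leave open the fluctuations in (1.1), which we expect to have order $(n/h)^{1/4}$.

### 1.6. Structure of the paper

Section 2 recalls the bijection and fixes notation. Section 3 states the main result (Theorem 3.1) and deduces it from three estimates on labels. Section 4 proves that the scheme is an expander. Section 5 proves the three estimates.

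## 2. Surfaces, maps, and labelings

### 2.1. Maps and conventions

We view maps as connected ribbon graphs whose edges may be twisted. Faces are boundary components, and a *root* is an oriented corner. A map with $E$ edges and $V$ vertices has $4E$ oriented corners, and its *Betti number* is $\beta=E-V+1$. A *unicellular* map, that is a map with one face, on a surface of type $h$ has $\beta=2h$. Its *contour* is the tour of its face.

We use the following standard facts.

- Deleting an edge changes the number of faces by at most one. If the number increases, the two ends of the edge were attached to different faces of what remains.
- An edge with different faces on its two sides is not a bridge, and deleting it merges these faces.
- Contracting an edge that is not a loop changes neither the surface nor the number of faces.

Throughout, $\mathbb S=\mathbb S_n$ is a surface of type $h=h_n$, with $h\to\infty$ and $h/n\to0$. Passing to subsequences, we may assume that these surfaces are all orientable or all non-orientable. We set

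$$
k=2h,\qquad \kappa=(90h/n)^{1/4},\qquad L=\kappa^{-1}\log h .
$$

An event holds *w.h.p.* if its probability tends to $1$. It holds *w.v.h.p.* if it fails with probability $o(h^{-A})$ for every $A$. The letter $C$ denotes constants that may change from line to line, and $n$ is always assumed large.

### 2.2. The bijection

A *labeling* of a connected graph is an integer function $\ell$ on its vertices that varies by at most $1$ along each edge. Labelings are considered up to translation. A corner has the label of its vertex.

**Theorem 2.1** ([CD, Theorem 3.2 and Section 3.4]). *There is a $2$-to-$1$ correspondence between pairs $(Q,v_0)$, where $Q$ is a rooted bipartite quadrangulation of $\mathbb S$ with $n$ faces and $v_0$ is a vertex, and rooted labeled unicellular maps $\mathfrak u$ on $\mathbb S$ with $n$ edges. With $d$ the graph distance in $Q$, it has the following properties.*

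*(B1) The vertices of $Q$ are $v_0$ and those of $\mathfrak u$, and $d(v_0,v)=\ell(v)-\min\ell+1$.*

*(B2) If $u$ and $v$ are visited by a contour interval on which all labels are at least $y$, then $d(u,v)\le \ell(u)+\ell(v)-2y+2$.*

*(B3) Each edge of $Q$ either joins $v_0$ to a corner of minimal label, or joins two corners of labels $i$ and $i-1$. In the second case, on one of the two contour arcs between these corners, all intermediate corners have label at least $i$.*

Property (B2) is the distance bounding lemma of [CD], and (B3) is read off Step R2 of their construction. From now on $Q$ is uniform and $v_0$ is a uniform vertex, so that $\mathfrak u$ is uniform.

### 2.3. Cores and schemes

Removing the leaves of $\mathfrak u$ recursively gives its *core*. We write $c$ for the number of edges of the core. Replacing each maximal chain of vertices of degree $2$ of the core by an edge gives the *scheme*. In general, a *scheme* is a unicellular map with all degrees at least $3$. A scheme of Betti number $k$ has between $k$ and $3k$ edges, and at most $2k$ vertices.

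The map $\mathfrak u$ is its core with a tree attached at each of the $2c$ corners. Given the labeled core, these trees form a uniform forest with $n-c$ edges. The increments of $\ell$ along the edges of the forest are independent and uniform in $\{-1,0,1\}$.

Follow the contour from the root. Write $+1$ when a tree edge is crossed away from the core, and $-1$ at every other step. The resulting *contour word* has $n-c$ letters $+1$ and $n+c$ letters $-1$. Together with the core, rooted at the first core edge-side met, it encodes the map bijectively. In particular it is uniform given $c$.

Root the scheme at a uniform oriented corner. By the last encoding, a labeled core with $c$ edges whose rooted scheme has $E$ edges has probability proportional to

$$
\frac{F(c)}{E},\qquad F(c)=c\binom{2n}{n-c}3^{-c}.
\tag{2.1}
$$

### 2.4. Labelings of a fixed graph

**Lemma 2.2.** *Let $H$ be a connected graph, and let $N(H)$ be its number of labelings.*

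*(a) If $e$ is not a loop, then $N(H)\le 3N(H/e)$.*

*(b) If $u$ and $v$ are at distance $j$, a uniform labeling satisfies $\mathbb E\cosh\big(\theta(\ell(v)-\ell(u))\big)\le(\cosh\theta)^j$ for all $\theta\ge0$.*

*Proof.* Integer functions that vary by at most $1$ along edges form a distributive lattice under $\max$ and $\min$. Hence any finite sets $A,B$ of such functions satisfy $|A||B|\le|A\vee B||A\wedge B|$, by Daykin's inequality [Da].

(a) Let $N_m$ count the labelings with increment $m$ along $e$. Then $N_0=N(H/e)$ and $N_1=N_{-1}$. Let $A$ and $B$ be the sets of functions with values $(0,1)$ and $(1,0)$ at the ends of $e$. The inequality gives $N_1^2\le N_0^2$.

(b) Let $v'$ be a neighbor of $v$, and let $N(p,q,r)$ count the functions with values $p,q,r$ at $u,v,v'$. For $m\ge0$, take the sets with values $(0,m,m+1)$ and $(2m,m,m-1)$. We get
$$
N(0,m,m+1)\,N(2m,m,m-1)\le N(2m,m,m+1)\,N(0,m,m-1).
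$$
Reflecting about $m$, this says that $N(0,m,m+1)\le N(0,m,m-1)$.

So, with $X=\ell(v)-\ell(u)$ and $\xi=\ell(v')-\ell(v)$, we have $X\,\mathbb E[\xi\mid X]\le0$. The addition formula gives $\mathbb E\cosh(\theta(X+\xi))\le\cosh\theta\cdot\mathbb E\cosh(\theta X)$. We conclude by induction on $j$. $\square$

## 3. Distances

### 3.1. Statement of the main result

Write $R(v)=\max_u d(v,u)$ for the radius of $Q$ seen from $v$, and $B(v,r)$ for the ball of center $v$ and radius $r$.

**Theorem 3.1.** *Let $(\mathbb S_n)$ be any sequence of surfaces, orientable or not, whose types satisfy $h\to\infty$ and $h/n\to0$. Let $Q$ be a uniform rooted bipartite quadrangulation of $\mathbb S_n$ with $n$ faces, and let $v_0,v_1$ be independent uniform vertices. With $L=(n/90h)^{1/4}\log h$, the following convergences hold in probability:*
$$
\frac{d(v_0,v_1)}{L}\to1,\qquad \frac{R(v_0)}{L}\to2,\qquad \frac{\min_vR(v)}{L}\to2,\qquad \frac{\operatorname{diam}Q}{L}\to3 .
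$$
*Moreover, for each $a\in(0,1]$, in probability,*
$$
\frac{\log\big(|B(v_0,aL)|/n\big)}{\log h}\to a-1 .
$$

Call *Brownian surface* any limit in distribution, along a subsequence and for the Gromov–Hausdorff–Prokhorov topology, of uniform bipartite quadrangulations of a fixed surface. Here distances are multiplied by $(9/8n)^{1/4}$ and the total mass is $1$. In the orientable case the limit exists and is unique [BM].

**Corollary 3.2.** *In a Brownian surface of type $h\to\infty$, the distance between two uniform points, the radius seen from a uniform point and the diameter are asymptotic in probability to $1$, $2$ and $3$ times $(80h)^{-1/4}\log h$.*

*Proof.* The laws of these three quantities are continuous for the topology considered. For each surface in the sequence, choose $n\ge h^2$ so large that, after division by $(80h)^{-1/4}\log h$, their laws are within Prokhorov distance $1/h$ of their discrete counterparts. Then apply Theorem 3.1, noting that $(9/8n)^{1/4}L=(80h)^{-1/4}\log h$. $\square$

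### 3.2. Three estimates on labels

The following propositions are proved in Section 5.

**Proposition 3.3.** *Let $u,v$ be independent uniform vertices of $\mathfrak u$, and fix $a>0$. Then*
$$
\mathbb P\big(\ell(v)-\ell(u)\ge aL\big)\le h^{-a+o(1)} .
$$
*The probability that moreover $u$ and $v$ lie in the same tree is at most $h^{-1-a+o(1)}$.*

**Proposition 3.4.** *Fix $\varepsilon>0$. W.v.h.p., every corner of $\mathfrak u$ lies in a contour interval that visits at least $nh^{-1-\varepsilon}$ distinct vertices, and on which labels vary by at most $1/\kappa$.*

Say that a tree with root $\rho$ *rises by* $y$ if it contains a label at least $\ell(\rho)+y$. Say that it *falls by* $y$ if it contains a label at most $\ell(\rho)-y$.

**Proposition 3.5.** *Fix $a,\varepsilon>0$, and choose $c$ of the $2c$ corners of the core as a function of the labeled core. If $a<1$, then w.v.h.p. at least $h^{1-a-\varepsilon}$ of the trees attached at these corners rise by $aL$. If $a>1$, then w.h.p. no tree of $\mathfrak u$ rises by $aL$. The same holds with "fall" in place of "rise".*

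### 3.3. Proof of Theorem 3.1

Fix a small $\varepsilon>0$. Let $\mathcal C$ be the event that every ball of radius $3/\kappa$ in $Q$ has at least $nh^{-1-\varepsilon}$ vertices. This event depends only on $Q$. It holds w.v.h.p. by Proposition 3.4 and (B2). On $\mathcal C$, a uniform vertex of $Q$ or of $\mathfrak u$ falls in a given such ball with probability at least $p=h^{-1-\varepsilon}/4$.

**Upper bounds.** Let $u,v$ be as in Proposition 3.3, and set $X_1=d(v_0,v)$, $X_2=R(v_0)$ and $X_3=\operatorname{diam}Q$. By (B1), we have $\ell(v)-\ell(u)=d(v_0,v)-d(v_0,u)$. This quantity is at least $X_j-12/\kappa$ in each of the following situations, where "near" means within distance $3/\kappa$:

- $j=1$, and $u$ is near $v_0$;
- $j=2$, $u$ is near $v_0$, and $v$ is near a vertex farthest from $v_0$;
- $j=3$, $v_0$ and $u$ are near one end of a diameter, and $v$ is near the other end.

Therefore
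$$
p^j\,\mathbb P(\mathcal C,\ X_j\ge aL)\le h^{-a+o(1)}.
$$
Since $\varepsilon$ is arbitrary, $X_j\le(j+o(1))L$ w.h.p. for $j=1,2,3$.

**Radius.** Let $\mu$ be a median of the labels of the core corners. Apply Proposition 3.5 to the $c$ highest corners and to the $c$ lowest ones. We get that w.v.h.p.
$$
\max\ell\ge\mu+(1-\varepsilon)L,\qquad \min\ell\le\mu-(1-\varepsilon)L .
\tag{3.1}
$$
Hence $R(v_0)\ge(2-2\varepsilon)L$ w.v.h.p. If $\mathcal C$ holds and some vertex has radius at most $(2-3\varepsilon)L$, this inequality fails with conditional probability at least $p$. So w.h.p.
$$
R(x)\ge(2-3\varepsilon)L\quad\text{for every vertex }x.
\tag{3.2}
$$

**Typical distance.** By the symmetry $\ell\mapsto-\ell$, the variable $\max\ell-\ell(v)$ has the law of $X_1-1$. It is therefore at most $(1+\varepsilon)L$ w.h.p. Thus, w.h.p.,
$$
X_1=R(v_0)-(\max\ell-\ell(v))\ge(1-3\varepsilon)L.
$$

**Diameter.** We first show that w.h.p. no tree both rises by $(1-\varepsilon)L$ and falls by $2\varepsilon L$. In such a tree, apply Proposition 3.4 with $\varepsilon/4$ at a highest and at a lowest corner. The two intervals avoid the label of the root, so they stay in the tree. This gives $n^2h^{-2-\varepsilon/2}$ pairs of vertices of the same tree whose labels differ by at least $(1+\varepsilon)L-2/\kappa$. By Proposition 3.3 and Markov's inequality, this has probability at most $h^{-\varepsilon/2+o(1)}$.

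By Proposition 3.5 there is therefore w.h.p. a tree $\mathfrak t$, with root $\rho$, that contains a vertex $x$ with $\ell(x)\ge\ell(\rho)+(1-\varepsilon)L$, and whose labels all lie in $[\ell(\rho)-2\varepsilon L,\ \ell(\rho)+\tfrac32L]$. By (3.2) there is a vertex $y$ with $d(\rho,y)\ge(2-3\varepsilon)L$. By (B2), this vertex is not in $\mathfrak t$.

Follow a geodesic from $x$ to $y$ until it first leaves the vertex set of $\mathfrak t$, and let $z$ be the vertex from which it leaves. We claim that $\ell(z)\le\ell(\rho)$. This is clear if $z=\rho$ or if the next vertex is $v_0$. Otherwise, each of the two contour arcs between the corners joined by the next edge contains a corner of $\rho$ in its interior, and (B3) gives the claim.

Now (B2) yields $d(\rho,z)\le4\varepsilon L+2$, and (B1) yields $d(x,z)\ge\ell(x)-\ell(z)$. Hence
$$
d(x,y)\ge \ell(x)-\ell(\rho)+d(\rho,y)-d(\rho,z)\ge(3-8\varepsilon)L-2 .
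$$

**Volumes.** W.h.p. $d(v_0,v)\ge(1-\varepsilon)L$. Every vertex $u\ne v_0$ of $B(v_0,aL)$ then satisfies $\ell(v)-\ell(u)\ge(1-a-\varepsilon)L$. Proposition 3.3 and Markov's inequality give $|B(v_0,aL)|\le nh^{a-1+2\varepsilon}$ w.h.p.

Conversely, (3.1) and the upper bound on $R(v_0)$ show that $\mu-\min\ell\le(1+\varepsilon/2)L$ w.h.p. By Proposition 3.5, at least $h^{a-2\varepsilon}$ trees with root label at most $\mu$ fall by $(1-a+\varepsilon)L$. By Proposition 3.4, each of them contains $nh^{-1-\varepsilon}$ non-root vertices of $B(v_0,aL)$. So $|B(v_0,aL)|\ge nh^{a-1-3\varepsilon}$ w.h.p. $\square$

## 4. The scheme is an expander

For a set $W$ of vertices of a graph, let $D(W)$ be the sum of their degrees. Let $e(W)$ be the number of edges inside $W$, and let $b(W)=D(W)-2e(W)$ be the number of edges leaving $W$.

**Proposition 4.1.** *For every $\varepsilon>0$ there are $\delta,\gamma>0$ with the following property. For every $\varepsilon'>0$, w.v.h.p. all vertex sets $W$ of the scheme of $\mathfrak u$ satisfy:*

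*(i) if $\varepsilon'\log h\le D(W)\le\delta k$, then $b(W)\ge(1-\varepsilon)D(W)/3$;*

*(ii) if $D(W)\ge\delta k$ and $D(W^c)\ge\delta k$, then $b(W)\ge\gamma k$.*

### 4.1. Weights

A *path* is a walk on $\mathbb Z$ with steps in $\{-1,0,1\}$. Give each step a weight $x<1/3$, and define $\kappa_x>0$ by $x(1+2\cosh\kappa_x)=1$. Note that $1-3x\sim\kappa_x^2/3$ as $x\to1/3$. The paths from $0$ to $m$ have total weight $e^{-\kappa_x|m|}/(2x\sinh\kappa_x)$. Those that are stopped at their first visit to $m$ have total weight $e^{-\kappa_x|m|}$.

Let $\eta=\eta_n\ge\kappa$ be a sequence tending to $0$, and define $x_\pm$ by $\kappa_{x_\pm}=(1\mp\eta)\kappa$. With step weight $x_\pm$, the paths from $0$ to $m$ have total weight
$$
\frac{3}{2\kappa}\exp\big(-(1\mp\eta)\kappa|m|+O(\eta)\big),
\tag{4.1}
$$
whether or not the empty path is allowed. We call a positive function $f$ on $\mathbb N$ *regular* if $f(0)=1$ and $x_-\le f(c+1)/f(c)\le x_+$ for all $c$, for some such sequence $\eta$.

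A *realization* of a connected graph $G$ is obtained by replacing each edge with a chain of at least one edge, and labeling the result. If it has $c$ edges in total, its weight is $f(c)$. Let $Z(G)$ be the total weight of the realizations of $G$. For $G$ with $E$ edges and $V$ vertices, set
$$
w(G)=\kappa^{E+V-1}Z(G),\qquad I(G)=\int_{\mathbb R^V/\mathbb R}\exp\Big(-\sum_{uv\text{ edge}}|y_u-y_v|\Big)\,dy .
$$
In the integral, one coordinate is fixed to $0$.

**Lemma 4.2.** *Let $f$ be regular.*

*(a) If $e$ is not a bridge, then $w(G)\le Cw(G\setminus e)$.*

*(b) If $e$ is not a loop, then $w(G)\le Cw(G/e)$.*

*(c) If $A$ is a forest of edges whose endpoints have total degree $D$, then $w(G/A)\le C^Dw(G)$.*

*(d) We have $w(G)=(3/2)^EI(G)\,e^{O(\eta E)}$.*

*Proof.* For (a), sum over the chain of $e$, using (4.1). For (b), Lemma 2.2(a) gives $Z(G)\le Z(G/e)\sum_{j\ge1}(3x_+)^j\le C\kappa^{-2}Z(G/e)$.

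For (c), start from a realization of $G/A$. In each tree of $A$, give the old label to one fixed vertex, and give the other vertices any labels within $1/\kappa$ of it. Realize the edges of $A$ arbitrarily. At each other half-edge of the tree, extend the old chain by a path that starts at the new label and is stopped at its first visit to the old label. This construction is injective. It shows that $Z(G)\ge C^{-D}\kappa^{-2|A|}Z(G/A)$.

For (d), apply (4.1) to all edges. Comparing the sum over labels with an integral costs a factor $e^{O(\kappa E)}$, and the factor $1\mp\eta$ is removed by scaling. $\square$

### 4.2. Total weight and size of the core

The *defect* of a scheme is $\operatorname{def}(G)=\sum_v(\deg v-3)$. We set
$$
\omega(G)=\kappa^{2\operatorname{def}(G)}w(G)=\kappa^{5\beta(G)-6}Z(G).
$$
Call a map *admissible* if it is orientable or if $\mathbb S$ is non-orientable. Let $\Omega_j$ be the sum of $\omega$ over the rooted admissible schemes of Betti number $j$. Let $\mathbb P_j$ be the probability measure on these schemes that is proportional to $\omega$.

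We need two known results. Let $t_h$ and $p_h$ be the Bender–Canfield constants of the orientable and non-orientable surfaces of type $h\ge1$. By [CMS, Corollary 10] and [CD, Section 4.1], each of them equals
$$
\frac{3^h}{(6h-3)\,2^{11h-7}\,\Gamma\big(\frac{5h-3}{2}\big)}\sum_G I(G),
$$
where the sum runs over the rooted cubic schemes on the corresponding surface. (In these references $I(G)$ is written as a sum over the orderings of the vertices.) Moreover,
$$
\log t_h=-\tfrac h2\log\tfrac{1440h}{e}+o(h),\qquad \log p_h=-\tfrac h2\log\tfrac{1440h}{e}+h\log4+o(h).
$$
The first formula is in [BGR]. The second follows from the recurrence analyzed by Garoufalidis and Mariño [GM] and proved by Carrell [Ca].

Consequently there is $\alpha>0$, depending only on the orientability of $\mathbb S$, such that
$$
\sum_G(3/2)^{E}I(G)=j!\,\alpha^je^{o(j)} .
\tag{4.2}
$$
Here the sum runs over the rooted admissible cubic schemes of Betti number $j$, and $j$ is even if $\mathbb S$ is orientable.

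**Lemma 4.3.** *For regular $f$, the quantity $\Omega_j$ equals the left side of (4.2) up to a factor $e^{O(\eta j)}$.*

*Proof.* By Lemma 4.2(d), the cubic schemes give this contribution. A scheme $G$ of defect $r$ is obtained from some cubic scheme $G^*$ by contracting $r$ edges. Lemma 4.2(c) gives $\omega(G)\le(C\kappa^2)^rw(G^*)$. Summing over the sets of contracted edges costs at most $(1+C\kappa^2)^{3j}$. $\square$

So far we have used only that $\kappa\to0$. The next lemma explains its value.

**Lemma 4.4.** *Let $c_0=\lfloor n\kappa^2/6\rfloor$. W.v.h.p. $c=(1+o(1))c_0$. Moreover, there is a regular $f$ such that the labeled core of $\mathfrak u$ can be coupled to coincide w.v.h.p. with a random core of the following kind. The law of its scheme is at most $Ck\,\mathbb P_k$, and given the scheme, a realization has probability proportional to $f(c)$.*

*Proof.* The function $F$ of (2.1) is log-concave. Since $c_0^2/n\asymp k\to\infty$, for $c_0/2\le c\le2c_0$ we have
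$$
1-3\frac{F(c+1)}{F(c)}=(1+o(1))\,\frac{c}{c_0}\cdot\frac{\kappa^2}{3}.
\tag{4.3}
$$
For a weight function $g$, let $\mathbb P^g$ be the law proportional to $g(c)$ on the realizations of rooted admissible schemes of Betti number $k$.

Let $x_0=F(c_0+1)/F(c_0)$ and $f_0(c)=x_0^c$. For fixed $s\in(-1,1)$, the weight $f_0(c)e^{s\kappa^2c/3}$ is regular for the parameter $\kappa\sqrt{1-s}$. Lemma 4.3 and the relation $Z=\kappa^{6-5k}\omega$ therefore give
$$
\mathbb E^{f_0}\big[e^{s\kappa^2c/3}\big]=(1-s)^{-5k/2}e^{o(k)} .
$$
Since $\kappa^2c_0/3\sim5k/2$, Chernoff's bound gives $\mathbb P^{f_0}(|c/c_0-1|>\varepsilon)\le e^{-\varepsilon^2k/C}$ for each small fixed $\varepsilon$.

Now let $g$ be log-concave and equal to $F$ for $|c/c_0-1|\le\varepsilon$. Then $g(c)\le F(c_0)x_0^{c-c_0}$ everywhere. By (4.3), the reverse inequality holds up to a factor $e^{C\varepsilon_1^2k+o(k)}$ when $|c/c_0-1|\le\varepsilon_1\le\varepsilon$. Taking $\varepsilon_1$ much smaller than $\varepsilon$, we get
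$$
\mathbb P^g(|c/c_0-1|>\varepsilon)\le e^{-\varepsilon^2k/2C}.
$$
We may thus let $\varepsilon$ tend to $0$ so slowly that this probability stays below $e^{-\sqrt k}$.

Let $f$ be proportional to $F$ on the window $|c/c_0-1|\le\varepsilon$, extended geometrically on both sides with the ratios that $F$ has at the ends of the window. It is log-concave, and it is regular by (4.3).

Starting from $\mathbb P^F$ or $\mathbb P^f$, insert the factor $1/E$ and condition the scheme to lie on $\mathbb S$. The first operation multiplies probabilities by at most $3$. The second multiplies them by at most $Ck$. Indeed, twisting a non-bridge edge of an orientable unicellular map gives a non-orientable unicellular map with the same graph.

Starting from $\mathbb P^F$ we obtain the law (2.1), and starting from $\mathbb P^f$ we obtain a law of the announced kind. The two laws coincide when conditioned on the window, and the window has very high probability under both. $\square$

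We fix this $f$ for the rest of the paper.

### 4.3. Ordering the labels

Take any scheme $G$ and a random realization of it, with weight $f(c)$. Set $Y(v)=\kappa(\ell(v)+u_v)$, where the $u_v$ are independent and uniform in $[0,1]$. Number the vertices $v_1,\dots,v_V$ of $G$ by decreasing $Y$, and put
$$
W_i=\{v_1,\dots,v_i\},\qquad D_i=D(W_i),\qquad b_i=b(W_i),\qquad g_i=Y(v_i)-Y(v_{i+1}).
$$

**Lemma 4.5.** *Let $m<V$. Given the order and $(g_i)_{i>m}$, the law of $(g_1,\dots,g_m)$ is at most $e^{C\eta D_m}$ times the law of independent exponential variables of rates $(1-\eta)b_i$.*

*Proof.* Normalize by $\ell(v_V)=0$. Condition on the values $Y(v_i)$ for $i>m$, and on the chains that are not incident to $W_m$. For each chain leaving $W_m$, condition also on its part between its outer endpoint and its first visit to the label $\ell(v_{m+1})$.

What remains to be chosen is $Y(v_1),\dots,Y(v_m)$ and at most $D_m$ paths with prescribed endpoints. Up to an error $O(\kappa D_m)$, the height differences spanned by these paths add up to $H/\kappa$, where $H=\sum_{i\le m}b_ig_i$.

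By regularity and (4.1), the conditional density of $(g_1,\dots,g_m)$ is proportional to a function that lies between $e^{-(1+\eta)H-C\eta D_m}$ and $e^{-(1-\eta)H+C\eta D_m}$. Divide the second bound by the integral of the first. $\square$

Given $\delta$, let $m_1$ be the first index with $D_i>\delta k$, and let $m_2$ be the first index with $D_i\ge2E-\delta k$. Suppose that $G$ has at most $3k$ edges and satisfies property (ii) of Proposition 4.1. Then $b_i\ge\gamma k$ for $m_1\le i<m_2$. Lemma 4.5 with $m=V-1$ gives
$$
\mathbb E\exp\Big(\frac{\gamma k}2\sum_{m_1\le i<m_2}g_i\Big)\le C^k.
$$
So there is $M=M(\gamma)\ge1$ such that w.v.h.p.
$$
Y(v_{m_1})-Y(v_{m_2})\le M.
\tag{4.4}
$$

### 4.4. Cutting large sets

A *leg* is a dangling half-edge, and *cutting* an edge replaces it by two legs. A *legged scheme* $\hat G$ is a unicellular map with legs in which all degrees, legs included, are at least $3$. Its weight is $\omega(\hat G)=\kappa^{2\operatorname{def}(\hat G)}w(\hat G)$, where the defect counts legs and $w$ ignores them.

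Deleting the legs, pruning the leaves and erasing the vertices of degree $2$ gives a scheme $G^\circ$, the *reduction* of $\hat G$. When the Betti number is $0$ or $1$, we take for $G^\circ$ the one-vertex map with that number of loops. We give these maps weight $1$, and set $\Omega_0=\Omega_1=1$.

If there are $s$ legs, the reduction contracts at most $s$ edges and does not increase the defect. By Lemma 4.2(b),
$$
\omega(\hat G)\le C^s\omega(G^\circ).
\tag{4.5}
$$

Conversely, numbered legs can be restored one at a time. Each new leg is attached in a corner, or at a new vertex on one side of an edge or of a leg. Hence, for $s\le k$:

$(*)$ *A family of at most $k$ reductions, with at most $3k$ edges in total, comes from at most $(Ck)^s$ families of legged schemes with $s$ numbered legs in total.*

In the counts below, rootings and automorphisms only contribute factors $O(k)$.

**Lemma 4.6.** *For every $\delta>0$ there is $\gamma>0$ such that property (ii) holds w.v.h.p. under $\mathbb P_j$, uniformly in $j\in[k/2,k]$.*

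*Proof.* Suppose that a set $W$ violates (ii), and cut the $b(W)<\gamma k$ edges leaving it. The result has at most $b(W)+1$ faces in total. Then cut edges that separate distinct faces until each component is unicellular.

In all we have cut $r\le2\gamma k$ edges, and we have obtained $m\le r+1$ admissible legged schemes. Their Betti numbers $k_1,\dots,k_m$ add up to $K=j-r+m-1$.

Since $|W|\le D(W)/3$, the components contained in $W$ have total Betti number at least
$$
e(W)-r-|W|\ge D(W)/6-3\gamma k\ge\delta k/7,
$$
provided that $\gamma$ is small. The same holds for $W^c$. Therefore
$$
\prod_ik_i!\le 2^{-\delta k/7}K!\le2^{-\delta k/7}\,j!\,(C/k)^{r-m+1}.
$$

The integral $I(G)$ is at most $2^{m-1}$ times the product of the integrals of the components. To see this, keep $m-1$ cut edges that connect the components, and bound the factors of the other cut edges by $1$. By Lemma 4.2(d) and (4.5), $\omega(G)$ is then at most $e^{o(k)}C^r$ times the product of the weights of the reductions.

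Number the cut edges and the components, and apply $(*)$. The total weight of the schemes that violate (ii) is at most
$$
e^{o(k)}\sum_{r,m}\frac{(Ck)^{2r}}{r!\,m!}\sum_{k_1,\dots,k_m}\prod_i\Omega_{k_i},
$$
where the last sum runs over the tuples just described.

Fix $\varepsilon=\delta/100$. By Lemma 4.3 and (4.2), we have $\Omega_i\le C_\varepsilon(1+\varepsilon)^i\,i!\,\alpha^i$ for all $i$, and $\Omega_j\ge j!\,\alpha^je^{-o(k)}$. The probability of violating (ii) is thus at most
$$
e^{o(k)}(1+\varepsilon)^k\,2^{-\delta k/7}\sum_{r\le2\gamma k}\ \sum_{m\le r+1}C_\varepsilon^{\,r+1}\,\frac{k^r}{r!}\,\frac{k^m}{m!}\binom{k+m}{m}.
$$
The double sum is $\exp(O(\gamma\log(1/\gamma))\,k)$. For small $\gamma$ the whole expression is exponentially small in $k$. $\square$

### 4.5. Cutting small sets

Small sets require a comparison between the numbers $\Omega_j$ that has no error factor $e^{o(k)}$.

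**Lemma 4.7.** *For $r\le k/16$ we have $\Omega_{k-r}\le(C/k)^r\,\Omega_k$.*

*Proof.* We may assume that $r$ is even if $\mathbb S$ is orientable. Take a scheme with law $\mathbb P_{k-r}$ and a random realization of it. Apply Lemma 4.6 and (4.4) with $\delta=1/8$. With probability at least $1/2$, there is an interval of length $2M/\kappa$ that contains the labels of both ends of at least $k/2$ edges.

Choose $2r$ of these edges. Put a new vertex in the middle of each, with a leg on a prescribed side. Then join the legs in pairs, so that the result is admissible and unicellular.

There are at least $(2r-1)!!/(r+1)$ ways to join them. In the orientable case, this is the number of rooted maps with $r$ edges, one vertex and one face [HZ]. In the non-orientable case every pairing works, since the twists can be chosen one at a time so as to keep a single face.

Each new vertex has at least $1/\kappa$ possible labels in the interval. We have replaced $2r$ chains, each of weight at most $C/\kappa$ by (4.1), with $5r$ chains, each of weight at least $1/(C\kappa)$. The weight of the realizations is thus multiplied by at least $C^{-r}\kappa^{-5r}$. Their contribution to $\omega$ is multiplied by at least $C^{-r}$.

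The new rooted scheme, together with its set of $r$ added edges, determines the old scheme and all the choices. Hence
$$
\binom{3k}{r}\Omega_k\ge C^{-r}\binom{\lceil k/2\rceil}{2r}\frac{(2r-1)!!}{r+1}\,\Omega_{k-r}.
$$
The lemma follows, since $\binom{3k}r\le(3k)^r/r!$ and $\binom{\lceil k/2\rceil}{2r}(2r-1)!!\ge(k/4)^{2r}/(2^rr!)$. $\square$

**Lemma 4.8.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. For every $\varepsilon'>0$, w.v.h.p. under $\mathbb P_k$, all sets $W$ with $\varepsilon'\log h\le D(W)\le\delta k$ satisfy $e(W)-|W|\le\varepsilon D(W)$.*

*Proof.* Let $W$ violate the inequality in a scheme $G$, and write $D=D(W)$. Let $p$ be the number of components of the subgraph induced by $W$. Set $s=e(W)-|W|+p$, so that $s\ge p+\varepsilon D$. We transform $G$ in three steps.

*Step 1.* Contract a spanning forest of this subgraph. The components become $p$ pairwise non-adjacent *special* vertices, which carry $s$ loops in total.

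*Step 2.* As long as a special vertex carries a loop, delete this loop. If two faces appear, both are incident to this vertex. Some edge at this vertex then separates them, and we delete it too.

The map stays connected and unicellular. In the end we have deleted the $s$ loops, and some number $q$ of edges with exactly one special end. We keep the other end of each of these $q$ edges as a leg.

*Step 3.* Add one leg at each special vertex. If only one edge remains at this vertex, contract that edge. Otherwise, expand the vertex into a tree of cubic vertices.

The result $\hat G$ is an admissible legged scheme with $p+q$ legs and Betti number $k-s-q$. Its defect is at most that of $G$. So Lemma 4.2(a)–(c) gives $\omega(G)\le C^D\omega(\hat G)$.

Number the $p$ legs of Step 3 and the $q$ legs of Step 2, in one of $p!\,q!$ ways. The pair $(G,W)$ is recovered from $\hat G$ by making the following choices.

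- The special vertices, which are found by contracting cubic trees of total size at most $D$ grown from the first $p$ legs: at most $C^D$ choices.
- The positions of the deleted half-edges around the special vertices, which of them belong to loops, and all the twists: at most $C^D$ choices.
- The pairing of the $2s$ half-edges of the loops, and the matching of the others with the last $q$ legs: at most $D^sq!$ choices.
- The plane forest that was contracted in Step 1: at most $C^D$ choices.

We take $\delta\le1/16$, so that Lemma 4.7 applies with $r=s+q\le D$. By (4.5) and $(*)$, the probability that such a set exists with given $D,p,s,q$ is at most
$$
Ck\cdot C^D\,\frac{D^s\,q!\,k^{p+q}}{p!\,q!}\cdot\frac{\Omega_{k-s-q}}{\Omega_k}
\le Ck\cdot C^D\Big(\frac Dk\Big)^{s-p}\frac{D^p}{p!}
\le Ck\cdot C^D\Big(\frac Dk\Big)^{\varepsilon D}.
$$
The constant $C$ does not depend on $\varepsilon$ or $\delta$. For small $\delta$, the last bound is at most $Ck\,(D/k)^{\varepsilon D/2}$. The sum over $p,s,q\le D$ and over $\varepsilon'\log h\le D\le\delta k$ is at most $\exp(-\varepsilon\varepsilon'(\log h)^2/4)$. $\square$

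*Proof of Proposition 4.1.* We have
$$
b(W)=D(W)-2|W|-2(e(W)-|W|)\ge D(W)/3-2(e(W)-|W|).
$$
So under $\mathbb P_k$, property (i) follows from Lemma 4.8 applied with $\varepsilon/6$, and property (ii) follows from Lemma 4.6. Lemma 4.4 transfers both to $\mathfrak u$. $\square$

## 5. Proof of the estimates on labels

By Lemma 4.4 we may work on the event $c\sim c_0$. On this event
$$
c/n\sim\kappa^2/6,\qquad c\asymp h\kappa^{-2},\qquad n\asymp h\kappa^{-4}.
$$

### 5.1. Differences of labels

*Proof of Proposition 3.3.* Fix $\lambda\in(0,1)$ and set $\theta=\lambda\kappa$. We bound exponential moments on the scheme, then on the core, then on the whole map. In the first two steps we use the weight $f$, as Lemma 4.4 allows. We fix a scheme that satisfies (i) and (ii), with $\varepsilon$ and $\varepsilon'$ small.

**The scheme.** We use the notation of Section 4.3. Let $m_0$ be the last index with $D_i\le\varepsilon'\log h$, or $0$ if there is none. For $D$ a power of $2$, let $H_D$ be the sum of the $g_i$ over the indices $m_0<i<m_1$ with $D<D_i\le2D$.

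These indices satisfy $b_i\ge(1-\varepsilon)D_i/3$. Since the $D_i$ increase by at least $3$ at each step, they also satisfy $\sum 3/D_i\le\log2+3/D$. Lemma 4.5, applied with $m$ the last of these indices, gives
$$
\mathbb E\,e^{\varepsilon DH_D}\le e^{C\eta D}\prod_i\Big(1-\frac{\varepsilon D}{(1-\eta)b_i}\Big)^{-1}\le\exp\big(\varepsilon D(\log2+C\varepsilon)\big).
$$
Hence, w.v.h.p., $H_D\le\log2+C\varepsilon+(\log h)^{3/2}/D$ for all $D$. Only values $D\ge\frac12\varepsilon'\log h$ occur, so the last terms add up to $o(\log h)$. Summing over $D$, we obtain
$$
Y(v_i)-Y(v_{m_1})\le(1+C\varepsilon)\log(k/D_i)+o(\log h)\qquad(m_0<i<m_1).
$$

Choose $\varepsilon$ so that $\lambda(1+C\varepsilon)\le1$, and note that $\sum_i\deg(v_i)/D_i\le C\log k$. It follows that w.v.h.p.
$$
\sum_i\deg(v_i)\,e^{\lambda(Y(v_i)-Y(v_{m_1}))}\le h^{1+o(1)}X^+,\qquad X^+=e^{\lambda(g_1+\dots+g_{m_0})}.
$$

Since the scheme is connected, we have $b_i\ge1$ for all $i<V$. Lemma 4.5 with $m=m_0$ thus gives
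$$
\mathbb E\big[X^+\mid\text{the order},\,(g_i)_{i>m_0}\big]\le h^{C_\lambda\varepsilon'}.
$$
The same argument applies to the lowest vertices, with $m_2$ in place of $m_1$. It produces a variable $X^-$ that depends only on the order and on $(g_i)_{i>m_0}$. So $\mathbb E[X^+X^-]\le h^{2C_\lambda\varepsilon'}$.

Set $\Sigma^\pm=\sum_v\deg(v)e^{\pm\theta\ell(v)}$, where the sum runs over the vertices of the scheme. Together with (4.4), we have shown that w.v.h.p.
$$
\Sigma^+\Sigma^-\le h^{2+o(1)}X^+X^-.
\tag{5.1}
$$

**The core.** By Lemma 2.2(a), lengthening one chain by an edge multiplies the total weight by at most $3x_+$. So a given chain has length greater than $j$ with probability at most $(3x_+)^j$. W.v.h.p., all chains therefore have length at most $\kappa^{-2}(\log h)^2$.

Let $\Lambda_e^+$ be the amount by which the labels of the chain $e$ exceed the larger label of its two endpoints. Condition on the labels of the scheme and on the other chains. Condition also on the part of $e$ that goes from its lower endpoint to its first visit to the label of the other endpoint.

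The rest of the chain is a path that returns to its starting label. Decomposing it at its first visit to height $y$ and using (4.1), we get $\mathbb P(\Lambda_e^+\ge y)\le Ce^{-2(1-\eta)\kappa y}$. Define $\Lambda_e^-$ symmetrically. By the Cauchy–Schwarz inequality, for any edges $e,e'$ and given the labels of the scheme,
$$
\mathbb E\big[e^{\theta\Lambda_e^++\theta\Lambda_{e'}^-}\big]\le C_\lambda.
$$

Let $S^\pm$ be the sum of $e^{\pm\theta\ell}$ over the $2c$ corners of the core. Combining these bounds with (5.1), we find an event $\mathcal G$, which holds w.v.h.p., such that
$$
\mathbb E[S^+S^-;\mathcal G]\le\kappa^{-4}h^{2+2C_\lambda\varepsilon'+o(1)}.
\tag{5.2}
$$

**The trees.** Condition on the labeled core. There are $\frac{\sigma}{2m+\sigma}\binom{2m+\sigma}{m}$ forests with $\sigma$ trees and $m$ edges. Fix a plane forest with $J$ edges, rooted at given corners of the core. An occurrence of it in $\mathfrak u$ has $2J$ additional corners, each of which carries a tree. So its expected number of occurrences is
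$$
\Big(1+\frac Jc\Big)\binom{2n}{n-c-J}\Big/\binom{2n}{n-c}\le q^J,\qquad q=e^{1/c}\,\frac{n-c}{n+c}=1-(1+o(1))\frac{\kappa^2}3 .
$$
The exponential moment of one increment is $\varphi=(1+2\cosh\theta)/3=1+(1+o(1))\lambda^2\kappa^2/3$. Both $\sum_jq^j$ and $\sum_j(q\varphi)^j$ are therefore at most $C_\lambda\kappa^{-2}$.

The ancestral lines of two vertices in different trees are two paths. In the same tree, they form a common trunk and two branches, and the trunk does not contribute to the difference of labels. The conditional expectation of $\sum_{u,v}e^{\theta(\ell(v)-\ell(u))}$ is thus at most
$$
C_\lambda\kappa^{-4}S^+S^-+C_\lambda\,c\,\kappa^{-6},
$$
where the second term bounds the contribution of the pairs in the same tree.

We divide by the number of pairs, which has order $h^2\kappa^{-8}$, and use (5.2). On $\mathcal G$, the two contributions are at most $h^{2C_\lambda\varepsilon'+o(1)}$ and $C_\lambda h^{-1}$. Finally $e^{\theta aL}=h^{\lambda a}$. Markov's inequality gives both statements, since $\varepsilon'$ is arbitrarily small and $\lambda$ is arbitrarily close to $1$. $\square$

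### 5.2. Continuity along the contour

*Proof of Proposition 3.4.* If $nh^{-1-\varepsilon}\le1$, an interval reduced to one corner suffices. Otherwise, set $\tau=\lceil nh^{-1-\varepsilon/2}\rceil\ge h^{\varepsilon/2}$. Split the contour into at most $2h^{1+\varepsilon/2}$ intervals whose lengths lie between $\tau$ and $2\tau$.

Condition on $c$. By the local limit theorem, any $n$ letters of the contour word have a law that is at most $C$ times that of independent letters of mean $-c/n$. So w.v.h.p. each interval contains at least $\tau/3$ letters $+1$. These letters lead to distinct vertices, and $\tau/3\ge nh^{-1-\varepsilon}$.

Let $(S_i)$ be the partial sums of the word. The distance in $\mathfrak u$ between the $i$-th and $j$-th corners is at most $S_i+S_j-2\min_{[i,j]}S$. Given the unlabeled map, the labeling is uniform, so Lemma 2.2(b) applies. For $|j-i|\le2\tau\le(n/c)^2$ and $p>4$, we obtain
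$$
\mathbb E|\ell_j-\ell_i|^p\le C_p\big(|j-i|^{1/2}+|j-i|\,c/n\big)^{p/2}\le C_p|j-i|^{p/4}.
$$

By dyadic chaining, the oscillation of the labels on one interval has $p$-th moment at most $C_p\tau^{p/4}$. It exceeds $1/\kappa$ with probability at most $C_p(\tau\kappa^4)^{p/4}\le C_ph^{-\varepsilon p/8}$. Since $p$ is arbitrary, a union bound completes the proof. $\square$

### 5.3. Extreme trees

*Proof of Proposition 3.5.* Condition on the labeled core, and let $(S_N)$ now be a walk with independent steps $\pm1$ of mean $-c/n$. The successive excursions of this walk above its running minimum encode independent trees. The forest of $\mathfrak u$ consists of $2c$ such trees, conditioned to have $n-c$ edges in total.

Any $j$ of these independent trees have $m$ edges in total with probability
$$
P_j(m)=\frac jN\,\mathbb P(S_N=-j),\qquad N=2m+j.
$$
The local limit theorem gives $P_{2c}(n-c)\ge C^{-1}cn^{-3/2}$. It also gives $P_c(m)\le Ccn^{-3/2}$ when $N\ge n/2$. When $N<n/2$, we have $P_c(m)\le CcN^{-3/2}e^{-c^2/CN}$, which is again at most $Ccn^{-3/2}$ because $c^2\ge n$.

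The joint law of any $c$ prescribed trees is therefore at most $C$ times the law of independent trees.

In an independent tree, each labeled edge has weight $t=(1-c^2/n^2)/12$, and the total weight is $T=2n/(n+c)$. Put $x=tT^2=\frac{n-c}{3(n+c)}$ and $U=e^{-\kappa_x}$, so that $\kappa_x\sim\kappa$. Bouttier, Di Francesco and Guitter [BDG] showed that the trees which do not fall by $i$ have total weight
$$
T\,\frac{(1-U^i)(1-U^{i+3})}{(1-U^{i+1})(1-U^{i+2})}.
$$
A tree thus falls by $i$ with probability
$$
\pi_i=\frac{U^i(1-U)(1-U^2)}{(1-U^{i+1})(1-U^{i+2})}.
$$

For $i=\lceil aL\rceil$ we get $c\,\pi_i=h^{1-a+o(1)}$. The case $a<1$ follows from Chernoff's bound for a binomial variable, and the case $a>1$ from a union bound. Rising is symmetric to falling. $\square$

## References

- [BCL] T. Budzinski, G. Chapuy, B. Louf, *Distances and isoperimetric inequalities in random triangulations of high genus*, Ann. Probab. (2025).
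- [BDG] J. Bouttier, P. Di Francesco, E. Guitter, *Geodesic distance in planar graphs*, Nuclear Phys. B 663 (2003).
- [BGR] E. A. Bender, Z. Gao, L. B. Richmond, *The map asymptotics constant $t_g$*, Electron. J. Combin. 15 (2008).
- [BHM] I. Benjamini, O. Häggström, E. Mossel, *On random graph homomorphisms into $\mathbb Z$*, J. Combin. Theory Ser. B 78 (2000).
- [BL] T. Budzinski, B. Louf, *Local limits of uniform triangulations in high genus*, Invent. Math. 223 (2021).
- [BM] J. Bettinelli, G. Miermont, *Compact Brownian surfaces II. Orientable surfaces*, arXiv:2212.12511.
- [Ca] S. R. Carrell, *The non-orientable map asymptotics constant $p_g$*, preprint (2014).
- [CD] G. Chapuy, M. Dołęga, *A bijection for rooted maps on general surfaces*, arXiv:1501.06942.
- [CMS] G. Chapuy, M. Marcus, G. Schaeffer, *A bijection for rooted maps on orientable surfaces*, SIAM J. Discrete Math. 23 (2009).
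- [CS] P. Chassaing, G. Schaeffer, *Random planar lattices and integrated superBrownian excursion*, Probab. Theory Related Fields 128 (2004).
- [Da] D. E. Daykin, *A lattice is distributive iff $|A||B|\le|A\vee B||A\wedge B|$*, Nanta Math. 10 (1977).
- [DKLP] J. Ding, J. H. Kim, E. Lubetzky, Y. Peres, *Diameters in supercritical random graphs via first passage percolation*, Combin. Probab. Comput. 19 (2010).
- [GM] S. Garoufalidis, M. Mariño, *Universality and asymptotics of graph counting problems in non-orientable surfaces*, J. Combin. Theory Ser. A 117 (2010).
- [HZ] J. Harer, D. Zagier, *The Euler characteristic of the moduli space of curves*, Invent. Math. 85 (1986).
- [JL] S. Janson, B. Louf, *Short cycles in high genus unicellular maps*, Ann. Inst. Henri Poincaré Probab. Stat. 58 (2022).
- [Ka] J. Kahn, *Range of cube-indexed random walk*, Israel J. Math. 124 (2001).
- [LG] J.-F. Le Gall, *Uniqueness and universality of the Brownian map*, Ann. Probab. 41 (2013).
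- [Li] T. Lions, *Typical distances in high-genus triangulations*, arXiv:2606.27357.
- [LL] T. Lions, B. Louf, *Large expander subgraphs in high genus triangulations*, arXiv:2602.14984.
- [Lo] B. Louf, *Large expanders in high genus unicellular maps*, Comb. Theory 2 (2022).
- [Mi] G. Miermont, *The Brownian map is the scaling limit of uniform random plane quadrangulations*, Acta Math. 210 (2013).
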